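\documentclass[a4paper,12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemme}[theo]{Lemma}
\numberwithin{equation}{section}

\def\aa{{\mathbb A}}
\def\cc{{\mathbb C}}
\def\z{{\mathbb Z}}
\def\bc{\backslash}
\def\lra{\leftrightarrow}
\def\lj{{\bf LJ}}
\def\tr{{\rm tr}\,}
\def\Tr{{\rm Tr}}
\def\Ind{{\rm Ind}}
\def\Hom{{\rm Hom}}
\def\Fix{{\rm Fix}}
\def\vol{{\rm vol}}
\def\reg{{\rm reg}}
\def\hh{{\mathcal H}}
\def\pp{{\mathcal P}}
\def\ii{{\mathcal I}}
\def\ad{{\mathcal A}_2}
\def\bg{{\bf G}}
\def\mm{{\bf m}}

\begin{document}
\title[Global Jacquet-Langlands in inner type $A$]
{Global Jacquet-Langlands correspondence for groups of inner type $A$ in characteristic $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Abstract:} Let $F$ be a global field of characteristic $p>0$. We establish a global Jacquet-Langlands correspondence for every connected reductive $F$-group of inner type $A$, for instance $SL_r(D)$. There is no restriction on $p$, on the division algebra $D$, or on the square integrable automorphic representations. Multiplicity one fails for these groups. What the correspondence preserves is the multiplicity averaged over the local packets at the ramified places. We also compute every individual multiplicity from local character identities.

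\tableofcontents

\section{Introduction}

We establish the global Jacquet-Langlands correspondence, over a global field $F$ of characteristic $p$, for all connected reductive groups of inner type $A$. The basic example is the inner form $SL_r(D)$ of $SL_n$, where $D$ is a central division algebra over $F$. The class also contains $GL_r(D)$, and it is stable under central isogenies, products and separable restriction of scalars. We treat the whole discrete spectrum, tempered or not, and $p$ may divide $n$. We also obtain the exact multiplicity of each representation.

The subject begins with Jacquet and Langlands \cite{JL}, for $GL_2$. Over number fields the inner forms of $GL_n$ were treated by Badulescu \cite{Ba} and by Badulescu and Renard \cite{BRe}. In characteristic $p$, Badulescu and Roche \cite{BRo} proved the correspondence and the multiplicity one theorems for $D^\times$. Theirs is the result we extend.

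For $SL_n$ there is no bijection preserving multiplicities. As Labesse and Langlands \cite{LL} discovered for $n=2$, representations come in packets, the multiplicity varies within a packet, and it may exceed one on an inner form. Hiraga and Saito \cite{HS} extended their work to the generic spectrum of inner forms of $SL_n$ over number fields. In characteristic $p$, the closest results we know are Labesse's treatment of $SL_2$ \cite{Lab}, the description of local packets in \cite{ABPS}, and the study of restriction of cusp forms in \cite{LS}.

Our main result, Theorem \ref{main}, has the following form. Fix a representation outside the ramified places, add the multiplicities over a packet at the ramified places, and divide by the length of the packet. This number is preserved by the correspondence. The correspondence for $GL_r(D)$ is only the first step of the proof. The essential point is the action of a character $\omega$, by multiplication, on a discrete series of $GL_r(D)$ which is stable under twisting by $\omega$. We show that this operator is exactly the product of local operators defined by endoscopic character identities (Theorem \ref{product}). The multiplicity formula (Theorem \ref{mult}) follows.

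The usual method would require a transfer of weighted orbital integrals, which is not available in characteristic $p$ (see \cite[\S12]{FL}). Instead we let the test function at one auxiliary place go to infinity in a generic direction, and we compare leading terms. In the twisted comparison the continuous spectrum is controlled by a norm estimate, so no twisted trace formula is needed.

Several ingredients come from earlier work. The use of very regular Iwahori functions goes back to Flicker \cite{Fl}, and the isolation of a part of the spectrum by Hecke operators to \cite{LV}, \cite{YZ} and \cite{BLZZ}. Proposition \ref{geom} is a variant of Arthur's splitting argument \cite{Ar}. The integrality argument of Section \ref{spectral} is Badulescu's \cite{Ba}. Section \ref{restriction} follows the method of \cite{LL}, \cite{HS} and \cite{LS}.

We do not treat outer forms, that is, unitary groups in three or more variables. Our local factors are defined by character identities, and we neither need nor prove their identification with characters of component groups.

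The second section collects the local tools and introduces the test functions. The third describes the groups and states the theorems. The fourth contains the proofs. The fifth gives two consequences, and an example showing that the averaging cannot be avoided.

\section{Local}

\subsection{Basic facts}

In this section $F$ is a local field of characteristic $p$, with ring of integers $O$ and uniformizer $\varpi$. Let $D$ be a central division algebra of dimension $d^2$ over $F$. Set $A=M_r(D)$, $n=rd$, $G'=A^\times$ and $G=GL_n(F)$. Whatever is said of $G'$ applies to $G$, by taking $d=1$. We write $\nu$ for the reduced norm and $P_g$ for the reduced characteristic polynomial. For an open set $\Omega$, we write $\hh(\Omega)$ for the space of locally constant functions with compact support in $\Omega$.

An element $g$ is {\bf regular} if $P_g$ has simple roots, and $G'_\reg$ is the set of such elements. The centralizer of $g$ is then $G'_g=(F[X]/P_g)^\times$, and we give volume one to its maximal compact subgroup. If $\omega$ is a character of $F^\times$ such that $\omega\circ\nu$ is trivial on $G'_g$, we set
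$$\Phi_\omega(f,g)=\int_{G'_g\bc G'}f(x^{-1}gx)\,\omega(\nu(x))\,dx,\qquad \Phi=\Phi_1 .$$

The next two facts are in \cite[\S2]{BRo}. Regular conjugacy classes correspond bijectively to the monic separable polynomials of degree $n$, prime to $X$, whose irreducible factors have degrees divisible by $d$. A locally constant class function supported on the conjugates of a compact subset $\Omega$ of $G'_\reg$ is the orbital integral of a function supported in any given neighborhood of $\Omega$.

We write $f\lra f'$ when $f'\in\hh(G'_\reg)$, $f\in\hh(G_\reg)$ is supported on classes coming from $G'$, and $\Phi(f,g)=\Phi(f',g')$ for regular elements with $P_g=P_{g'}$. Every $f'\in\hh(G'_\reg)$ has such an $f$.

\subsection{Transfer of unitary representations}

\begin{theo}[\cite{BHLS}, \cite{Se}]\label{unitary}
{\rm (a)} Normalized parabolic induction to $G'$ takes irreducible unitary representations to irreducible ones.

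{\rm (b)} Let $\pi$ be an irreducible unitary representation of $G$. Either $\tr\pi(f)=0$ for all $f\lra f'$, or there are a unique irreducible unitary representation $\lj(\pi)$ of $G'$ and a sign $\varepsilon$ such that $\tr\pi(f)=\varepsilon\,\tr\lj(\pi)(f')$ for all $f\lra f'$.
\end{theo}

In the second case $\pi$ is called {\bf compatible}. The map $\lj$ preserves central characters and commutes with twisting.

Let $\pi$ be an irreducible representation of $G'$. An {\bf $\omega$-operator} of $\pi$ is a non zero operator $I$ such that $\pi(g)I=\omega(\nu(g))I\pi(g)$ for all $g$. It is unique up to a scalar.

\begin{theo}[\cite{Le1}, \cite{Le2}]\label{integrable}
If $I$ is an $\omega$-operator of $\pi$, the distribution $f\mapsto\tr(\pi(f)I)$ is given by a locally integrable function.
\end{theo}

So this distribution is non zero on $\hh(G'_\reg)$. Likewise, the traces of irreducible representations remain linearly independent on $\hh(G'_\reg)$.

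\subsection{Transfer of twisted orbital integrals}\label{twistedlocal}

Let $E$ be a cyclic $F$-algebra of degree $m$, with generator $\theta$ of its Galois group. Let $\omega$ be a character of $F^\times$ with kernel $N_{E/F}E^\times$. Suppose that $E$ is embedded in $A$, and that $A$ is a free $E$-module. The centralizer $B$ of $E$ is an Azumaya $E$-algebra of degree $k=n/m$. We set $H=B^\times$. The character $\omega\circ\nu$ is trivial on $H$.

For $\gamma\in H\cap G'_\reg$, let $Q_\gamma\in E[X]$ be its reduced characteristic polynomial in $B$. Consider the product of resultants
$$\tilde\Delta(\gamma)=\prod_{0\le i<j<m}{\rm Res}(\theta^iQ_\gamma,\theta^jQ_\gamma)\in E^\times .$$
It is multiplied by $(-1)^{k(m-1)}$ under $\theta$. Choose $\beta\in E^\times$ with the same property. As in \cite{Wa} and \cite{HH}, the transfer factor is
$$\Delta(\gamma)=\omega\big(\beta\tilde\Delta(\gamma)\big)\,\big|\tilde\Delta(\gamma)^2\nu(\gamma)^{k-n}\big|^{1/2}.$$
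Its absolute value is $|D_{G'}(\gamma)/D_H(\gamma)|^{1/2}$, where $D_{G'}$ and $D_H$ are the Weyl discriminants. We call $f^H\in\hh(H)$ a {\bf transfer} of $f\in\hh(G')$ if
$$\Phi(f^H,\gamma)=\Delta(\gamma)\Phi_\omega(f,\gamma)\qquad(\gamma\in H\cap G'_\reg).$$
By the facts recalled above, every $f\in\hh(G'_\reg)$ has a transfer in $\hh(H\cap G'_\reg)$. For such $f$ we always choose $f^H$ in this space.

Suppose now that $A=M_n(F)$, that $E/F$ is unramified, that $O_E\subset M_n(O)$ and that $\beta$ is a unit. Give volume one to $K=GL_n(O)$ and to $K\cap H$. A Satake parameter of $G$ is an unordered $n$-tuple $c$ of non zero complex numbers, and $\hat h(c)$ denotes the Satake transform of a spherical function $h$. A Satake parameter $c$ of $H$ consists of one $k$-tuple for each field factor $E_w$ of $E$. Replacing each entry by all its $[E_w:F]$-th roots gives a Satake parameter $c^F$ of $G$.

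\begin{theo}[Fundamental lemma, \cite{HL1}, \cite{HL2}]\label{fl}
In this unramified situation, a spherical function $h$ has as a transfer the spherical function $h^H$ defined by $\widehat{h^H}(c)=\hat h(c^F)$.
\end{theo}

We return to the general situation. Let $\pi$ and $\tau$ be irreducible unitary representations of $G'$ and $H$. The {\bf normalized operator} $I(\pi,\tau)$, if it exists, is the $\omega$-operator of $\pi$ such that
\begin{equation}\label{identity}
\tr\big(\pi(f)I(\pi,\tau)\big)=\tr\tau(f^H)\qquad\text{for all }f\in\hh(G'_\reg).
\end{equation}
It is unique by Theorem \ref{integrable}. It depends only on $\pi$, $\tau$ and the local data $(E\subset A,\omega,\theta,\beta)$.

\begin{lemme}\label{split}
If $\omega=1$ and $I(\pi,\tau)$ exists, then it is the identity.
\end{lemme}

{\bf Proof.} Here $E=F^m$, the group $H$ is a Levi subgroup, and $\tr\tau(f^H)=\tr\Ind(\tau)(f)$. The representation $\Ind(\tau)$ is irreducible and $I(\pi,\tau)$ is a scalar. By linear independence of traces this scalar is $1$.\qed

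\subsection{Two sequences of test functions}

Let $n\ge2$. Fix integers $\mu_1>\dots>\mu_n$ with sum zero, such that {\it no proper non empty subfamily has sum zero}. One may take $\mu=(n-1,\dots,2,1,-n(n-1)/2)$. For a Satake parameter $c$ and $w\in{\mathfrak S}_n$, set
$$c^{w\mu}=\prod_i c_{w(i)}^{\mu_i},\qquad R(c)=\max_w|c^{w\mu}| .$$
For $N\ge1$, let $h_N$ be the spherical function on $G$ with $\hat h_N(c)=\sum_w(c^{w\mu})^N$. Let $\ii$ be the standard Iwahori subgroup, and set
$$\phi_N=\vol(\ii)^{-1}\,[\ii\varpi^{N\mu}\ii:\ii]^{-1/2}\,1_{\ii\varpi^{N\mu}\ii}.$$
Both functions are supported on elements whose determinant is a unit.

\begin{lemme}\label{test}
{\rm (a)} Let $P$ be a parabolic subgroup with unipotent radical $U$, and let $W\ne0,F^n$ be a subspace stable under $P$. Let $g\in P$ and $x\in G$. If $\int_Uh_N(x^{-1}gyx)\,dy\neq0$, then the valuation of $\det(g|W)$ is a non zero multiple of $N$.

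{\rm (b)} The function $\phi_N$ is the $N$-th convolution power of $\phi_1$. It is supported on the set of elements whose eigenvalues have valuations $N\mu_1,\dots,N\mu_n$, and $|D_G|^{1/2}\Phi(\phi_N,\cdot)$ is the characteristic function of this set.

{\rm (c)} Let $\pi$ be a subquotient of the unramified principal series with parameter $c$. Then $\dim\pi^\ii\le n!$, and the eigenvalues of $\phi_1$ on $\pi^\ii$ are among the $c^{w\mu}$.

{\rm (d)} If $\pi$ is irreducible and spherical with parameter $c$, then neither $\hat h_N(c)$ nor $\tr\pi(\phi_N)$ is $o(R(c)^N)$ as $N\to\infty$.
\end{lemme}

{\bf Proof.} By the Iwasawa decomposition, the integral in (a) is a multiple of a value of the constant term of $h_N$ along $P$. This constant term has the same Satake transform as $h_N$. Hence the valuation of $\det(g|W)$ is $N$ times a sum of $\dim W$ of the $\mu_i$.

Assertions (b) and (c) are standard (\cite{Ca1}, \cite{Ca2}, \cite{Fl}). If $M_0$ is the diagonal torus, the map $(x,t)\mapsto x^{-1}\varpi^{N\mu}tx$ is a bijection from $(M_0(O)\bc\ii)\times M_0(O)$ onto $\ii\varpi^{N\mu}\ii$. The action of $\phi_1$ on $\pi^\ii$ is that of $\varpi^\mu$ on the normalized Jacquet module.

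An irreducible spherical representation embeds in the antidominant principal series \cite{Ca2}. So one eigenvalue of $\phi_1$ on $\pi^\ii$ has modulus $R(c)$. Each sequence in (d) is therefore a sum of $N$-th powers of complex numbers with largest modulus $R(c)$. For infinitely many $N$ the arguments of these powers are all close to $0$. This gives (d).\qed

If $E=F^m$ and $H=GL_k(F)^m$ is the standard Levi subgroup, (b) shows that $\phi_N$ has the transfer
\begin{equation}\label{iwtransfer}
\phi_N^H=\sum_{\mu'}(\phi^{H,\mu'})^{*N}.
\end{equation}
Here $\mu'$ runs over the rearrangements of $\mu$ which decrease in each block, and $\phi^{H,\mu'}$ is the analogue of $\phi_1$ for $H$ and $\mu'$. Assertion (c) holds for each $\phi^{H,\mu'}$.

\begin{lemme}\label{dominance}
Let $c^1,\dots,c^l$ be Satake parameters of unitary representations of general linear groups, of total size $n$. Let $z_1,\dots,z_l\in\cc^\times$. Suppose that $c=(z_1c^1,\dots,z_lc^l)$ is also the parameter of a unitary representation. Then $R(c^1,\dots,c^l)\le R(c)$, with equality only if all $|z_j|=1$.
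\end{lemme}

{\bf Proof.} Let $e\in{\mathbb R}^n$ be the vector of logarithms of the moduli of the entries of $(c^1,\dots,c^l)$. The corresponding vector for $c$ is $e+x$, where $x$ equals $\log|z_j|$ on the $j$-th block. Unitary representations are hermitian, so each block of $e$, and also $e+x$, is a permutation of its own negative. It follows that $e-x$ is a permutation of $e+x$, and that $\|e+x\|^2=\|e\|^2+\|x\|^2$.

Let $s_i$ be the sum of the $i$ largest coordinates. It is a convex symmetric function, so $s_i(e)\le s_i(e+x)$. If equality holds for every $i$, then $e$ is a permutation of $e+x$, and $x=0$. Finally $s_n$ vanishes on both vectors, so on both of them $\log R=\sum_{i<n}(\mu_i-\mu_{i+1})s_i$.\qed

\section{Main result}

\subsection{Basic facts}\label{groups}

From now on $F$ is a global field of characteristic $p$, and $\aa$ is its ring of adeles. Let $\deg:\aa^\times\to\z$ be the surjective degree map. Fix an idele $a$ of degree $\pm1$, with $|a|>1$ and $a_v=1$ for almost all $v$, and set $J=a^\z$. A lower index $S$ refers to the places in $S$, and an upper index $S$ to the places outside $S$.

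A connected reductive $F$-group is of {\bf inner type $A$} if its adjoint group is of the form ${\bf A}^\times/Z$, with
$${\bf A}^\times=\prod_i{\rm Res}_{F_i/F}A_i^\times,\qquad Z=\prod_i{\rm Res}_{F_i/F}{\mathbb G}_m .$$
Here $F_i/F$ is finite and separable, and $A_i=M_{r_i}(D_i)$ is a central simple $F_i$-algebra of degree $n_i=r_id_i$, with $D_i$ a division algebra. The reduced norms give a morphism $\nu:{\bf A}^\times\to Z$. For a morphism of tori $\kappa:C\to Z$ we set
\begin{equation}\label{standard}
\bg'_+={\bf A}^\times\times C,\qquad\delta(g,t)=\nu(g)\kappa(t)^{-1},\qquad\bg'=\ker\delta .
\end{equation}
Replacing $A_i$ by $M_{n_i}(F_i)$ gives the quasi-split inner forms $\bg_+$ and $\bg$. With a single factor and $F_1=F$, the choice $C=1$ gives $SL_r(D)$ and $SL_n$, and the choice $\kappa={\rm id}$ gives $GL_r(D)$ and $GL_n$. Since $F$ has no real place, $\nu$ and $\delta$ are onto on rational, local and adelic points.

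\begin{lemme}
Every group of inner type $A$ is the quotient of a group $\bg'$ as in {\rm (\ref{standard})} by a central torus isomorphic to $Z$.
\end{lemme}

{\bf Proof.} Let $L$ be the group, and let $L_1$ be the fiber product of $L$ and ${\bf A}^\times$ over the adjoint group. It is a central extension of $L$ by $Z$, hence connected and reductive. Its derived group maps onto $\ker\nu$ by a central isogeny, which is an isomorphism because $\ker\nu$ is simply connected. Let $C$ be the quotient of $L_1$ by its derived group, and let $\kappa$ be induced by $\nu$. The natural map $L_1\to\bg'$ is a morphism of extensions of $C$ by $\ker\nu$, so it is an isomorphism.\qed

By Hilbert's Theorem 90, the quotient map is onto on rational, local and adelic points. So the representations of the quotient are those of $\bg'$ which are trivial on the central torus, and automorphic multiplicities are unchanged. The groups $\bg$ and $\bg'$ have the same center, and $\lj$ preserves central characters. {\it It is therefore enough to state and prove the theorems for the groups {\rm (\ref{standard})}.}

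Let $V$ be the finite set of places of $F$ above which some $D_i$ is ramified. At the places of $F_i$ not above $V$, fix isomorphisms of $D_i$ with $M_{d_i}$, preserving integral structures almost everywhere. We apply them {\it entry by entry} to $A_i=M_{r_i}(D_i)$. This identifies $\bg'(\aa^V)$ with $\bg(\aa^V)$. The entrywise form of the identification matters, because conjugation by $GL_n(\aa^V)$ does not preserve automorphy on $SL_n$.

Let $\Pi$ be an irreducible unitary representation of $\bg'_{+,v}$. Its restriction to $\bg'_v$ is a finite direct sum of irreducible representations, which are conjugate under $\bg'_{+,v}$. Two such restrictions have a common constituent only if the two representations differ by a character of $\bg'_{+,v}/\bg'_v$, and then the restrictions are isomorphic (see \cite[\S4]{LS}). The set $\pp$ of isomorphism classes of constituents is a {\bf packet}. Its {\bf length} $\ell(\pp)$ is the length of the restriction, multiplicities included. Packets of $\bg'_V$ are products of local packets. Since $\lj$ commutes with twisting, it induces a map from the compatible packets of $\bg_V$ to the packets of $\bg'_V$.

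\subsection{Automorphic representations}\label{auto}

Let $L$ be a connected reductive $F$-group. Let $J_L$ be the group of values at $a$ of the central cocharacters of $L$ defined over $F$. A {\bf discrete series} of $L$ is the space of smooth vectors of an irreducible subrepresentation of $L^2(L(F)\bc L(\aa),\xi)$, where $\xi$ is a unitary character of $J_L$. We write $\ad(L)$ for the sum of the discrete series, and $\mm(\pi)$ for the multiplicity in $\ad(L)$ of an irreducible admissible representation $\pi$. For each $\xi$, the $\xi$-part of $\ad(L)$ is admissible \cite[V.3]{MW2}.

We keep the letters $G=GL_n$ and $G'=A^\times$ for the case of one central simple $F$-algebra $A=M_r(D)$, with $n=rd$. We will use four known facts. In (A) and (B), the idele $a$ may be replaced by any idele of absolute value $>1$.

\smallskip
{\bf (A) Spectral decomposition} \cite[VI.2]{MW2}. For a standard Levi subgroup $M$ of $G'$ with $l$ blocks, let $\Lambda_M$ be the compact group of characters $(g_j)\mapsto\prod_{j=1}^lz_j^{\deg\nu(g_j)}$ which are unitary and trivial on $J$. Let $K$ be an open compact subgroup. The orthogonal complement of the discrete spectrum in $L^2(G'(F)J\bc G'(\aa))^K$ embeds, as a unitary Hecke module, in a finite sum of Hilbert integrals $\int_{\Lambda_M}\Ind(\sigma\otimes\lambda)^Kd\lambda$. Here $M\neq G'$, and $\sigma$ is a discrete series of $M$.

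\smallskip
{\bf (B) Reduction theory} \cite[I.2.1, I.4.1, I.4.11]{MW2}. For integers $e_1\ge\dots\ge e_r=0$, set $a^e={\rm diag}(a^{e_1},\dots,a^{e_r})$. There is a compact set ${\mathcal C}$ such that the sets $a^e{\mathcal C}$ cover $G'(F)J\bc G'(\aa)$. If $\varphi$ lies in a discrete series, the integral of $|\varphi|^2$ over the image of $a^e{\mathcal C}$ is $O(\exp(-\epsilon e_1))$ for some $\epsilon>0$. This follows from the bound for $\varphi$ in terms of its cuspidal exponents, which are strictly negative.

\smallskip
The {\bf system} $c(\pi)$ of $\pi$ is the family of its Satake parameters at almost all places. Concatenation of systems is written $\boxplus$.

\smallskip
{\bf (C) The discrete spectrum of $GL_n$} (\cite{MW1}, \cite{JS}, \cite{Sh}). It has multiplicity one. The discrete series are the representations $MW(\rho,s)$, with $s|n$ and $\rho$ a unitary cuspidal representation of $GL_{n/s}$. Wherever $\rho$ is spherical so is $MW(\rho,s)$, and its parameter is that of $\boxplus_{j=1}^s\,\rho|\det|^{(s+1)/2-j}$. If a system is a sum of systems of cuspidal representations, unitary or not, then these representations are unique up to order. Consequently {\it a system is a sum of systems of discrete series in at most one way}.

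\smallskip
{\bf (D) Automorphic induction} (\cite{HL2}, or \cite{Laf2} and Clifford theory). Let $\pi=MW(\rho,s)$ be stable under twisting by an idele class character $\omega$ of order $m$. Then $m|n$. Let $E/F$ be the cyclic extension attached to $\omega$. There is a discrete series $\tau=MW(\rho_E,s)$ of $GL_{n/m}$ over $E$ with $c(\tau)^F=c(\pi)$, and it has $m$ distinct Galois conjugates. We call $\tau$ a {\bf descent} of $(\pi,\omega)$. On $\aa^\times$, the central characters of $\pi$ and $\tau$ differ by a character of order at most $2$.

\subsection{Claim of the correspondence}

\begin{theo}\label{main} {\bf Global Jacquet-Langlands correspondence in inner type $A$.}

For every packet $\pp'$ of $\bg'_V$ and every irreducible admissible representation $\pi^V$ of $\bg(\aa^V)=\bg'(\aa^V)$,
$$\frac1{\ell(\pp')}\sum_{\pi'_V\in\pp'}\mm(\pi'_V\otimes\pi^V)
=\sum_{\lj(\pp)=\pp'}\ \frac1{\ell(\pp)}\sum_{\pi_V\in\pp}\mm(\pi_V\otimes\pi^V).$$
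The multiplicities are taken in $\ad(\bg')$ on the left and in $\ad(\bg)$ on the right.
\end{theo}

Call a discrete series of $G$ {\bf $A$-compatible} if its components at the places of $V$ are compatible. For $\bg'=G'$, packets have one element and length one, and the theorem amounts to the following statement. We will prove this case first. For $r=1$ it is the main result of \cite{BRo}.

\begin{prop}\label{gl}
There is a bijection $\pi\mapsto\pi'$ from the $A$-compatible discrete series of $G$ onto the discrete series of $G'$, with $\pi'_v=\lj(\pi_v)$ for $v\in V$ and $\pi'_v=\pi_v$ for $v\notin V$. Two discrete series of $G'$ which agree at almost all places are equal as spaces of functions.
\end{prop}

If $\pi\otimes\omega\simeq\pi$, multiplication by the function $\omega\circ\nu$ is therefore an operator $I_\omega$ on the space $\pi'$.

\begin{theo}\label{product} {\bf Product formula.}

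Let $\pi$ be an $A$-compatible discrete series of $G$ with $\pi\otimes\omega\simeq\pi$. Let $E$ and $\tau$ be as in {\rm (D)}.

{\rm (a)} The field $E$ embeds in $A$. If $B$ is its centralizer, then $\tau$ is $B$-compatible. So it defines a discrete series $\tau'$ of $H=B^\times$.

{\rm (b)} Choose the embedding, $\theta\in{\rm Gal}(E/F)$ and $\beta\in E^\times$ globally. Then $I(\pi'_v,\tau'_v)$ exists at every place, it fixes the spherical vector at almost every place, and
$$I_\omega=\bigotimes_vI(\pi'_v,\tau'_v).$$
\end{theo}

A {\bf parameter} $\psi$ is an orbit of discrete series $\Pi=(\otimes_i\pi_i)\otimes\chi$ of $\bg_+$ under twisting by the characters $\omega\circ\delta$, where $\omega=(\omega_i)$ is a unitary character of $Z(F)\bc Z(\aa)$. It is {\bf compatible} if each $\pi_i$ is $A_i$-compatible. We then choose $\Pi$ in $\psi$ and set $\Pi'=(\otimes_i\pi_i')\otimes\chi$. The stabilizer of $\Pi$, which is also that of $\Pi'$, is the finite group
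$$X_\psi=\{\omega:\ \omega\circ\kappa=1,\ \ \pi_i\otimes\omega_i\simeq\pi_i\text{ for all }i\}.$$
For $\omega\in X_\psi$, let $I_{\omega,v}$ be the tensor product of the normalized operators of Theorem \ref{product}, over all $i$ and all places of $F_i$ above $v$. It commutes with $\bg'_v$. For an irreducible representation $\pi_v$ of $\bg'_v$ we set
$$\langle\omega,\pi_v\rangle=\tr\big(I_{\omega,v}\,\big|\,\Hom_{\bg'_v}(\pi_v,\Pi'_v)\big).$$
This number is determined by the local identities (\ref{identity}). It is zero if $\pi_v$ is not in the packet of $\Pi'_v$.

\begin{theo}\label{mult} {\bf Multiplicity formula.}

We have $\ad(\bg')=\bigoplus_\psi{\mathcal A}_\psi$, where $\psi$ runs over the compatible parameters and ${\mathcal A}_\psi\ne0$ is the space of restrictions to $\bg'(\aa)$ of the functions in $\Pi'$. The multiplicity in ${\mathcal A}_\psi$ of an irreducible admissible representation $\pi=\otimes\pi_v$ is
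$$\mm_\psi(\pi)=\frac1{|X_\psi|}\sum_{\omega\in X_\psi}\prod_v\langle\omega,\pi_v\rangle .$$
\end{theo}

\section{The proof}

Up to Section \ref{comparison} we work with $G$ and $G'$, and we assume $n\ge2$. A place $u\notin V$ with $a_u=1$ is called {\bf auxiliary}. The functions $h_N$ and $\phi_N$ will be placed at $u$.

\subsection{Transfer of regular global orbits}

\begin{lemme}\label{orbits}
A regular conjugacy class of $G'(F)$ is determined by its characteristic polynomial. A regular class of $G(F)$ comes from $G'(F)$ if and only if it comes from $G'_v$ for every $v\in V$. If $\gamma\in G'(F)$ is regular, the $\gamma$-stable $D$-subspaces of $D^r$ correspond bijectively to the monic factors of $P_\gamma$ in $F[X]$.
\end{lemme}

{\bf Proof.} Let the $P_j$ be the irreducible factors of the polynomial. The local conditions say that $F[X]/P_j$ splits $D$ at every place. It then splits $D$, so it is a maximal subfield of $M_{\deg P_j/d}(D)$. This gives an element of $G'(F)$ with the required polynomial. The other assertions follow from the decomposition of $D^r$ into the kernels of the $P_j(\gamma)$ and from the Skolem-Noether theorem.\qed

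\begin{lemme}\label{generic}
Let $u$ be auxiliary and let $\Omega\subset G'(\aa^u)$ be compact. Consider the pairs $(z,\gamma)\in J\times G'(F)$ such that $\nu(\gamma)$ is a unit at $u$ and $z\gamma$ has, outside $u$, the characteristic polynomial of an element of $\Omega$. Then $z$ stays in a finite set. The valuation at $u$ of $Q(0)$, for $Q\in F[X]$ a monic factor of $P_\gamma$, is bounded independently of the pair. In particular, for large $N$ it is never a non zero multiple of $N$.
\end{lemme}

{\bf Proof.} The integer $n\deg z=\deg\nu(z\gamma)$ is bounded. So the roots of $P_\gamma$ have bounded valuations at each place $v\ne u$, and they are units outside a fixed finite set of places. Apply the product formula to $Q(0)\in F^\times$.\qed

\subsection{Separation of systems}

Let $S\supset V$ be finite and let $\hh^S$ be the spherical Hecke algebra of $G(\aa^S)$. An {\bf $S$-system} is a family $(c_v)_{v\notin S}$ of Satake parameters, that is, a character $h\mapsto\hat h(c)$ of $\hh^S$. Given $S$-systems $c^1,\dots,c^l$ of total size $n$, their {\bf family} is the set of $S$-systems
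$$\big(z_1^{\deg v}c^1_v,\dots,z_l^{\deg v}c^l_v\big)_{v\notin S},\qquad z\in(\cc^\times)^l .$$
In particular, a discrete series of a Levi subgroup which is spherical outside $S$ has a family.

\begin{lemme}\label{multiplier}
Let ${\mathcal F}$ be a finite union of families and of single $S$-systems, and let $c\notin{\mathcal F}$. There is $h\in\hh^S$ with $\hat h(c)=1$ and $\hat h=0$ on ${\mathcal F}$.
\end{lemme}

{\bf Proof.} By taking products we may assume that ${\mathcal F}$ is a single system, which is trivial, or one family. A family defines a ring morphism $\hh^S\to\cc[z_1^{\pm1},\dots,z_l^{\pm1}]$. It is integral, because a non zero multiple of $z_j^{\pm\deg v}$ is a root of a monic polynomial with coefficients in the image. By lying over, every character of $\hh^S$ which vanishes on the kernel belongs to the family. So the kernel contains an element which does not vanish at $c$.\qed

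\subsection{Trace formula in characteristic $p$}

Let $f\in\hh(G'(\aa))$. For a standard parabolic subgroup $P=MU$ with $|P|$ blocks, set
$$K_P(x)=\sum_{z\in J}\sum_{\gamma\in M(F)}\int_{U(\aa)}f(zx^{-1}\gamma yx)\,dy .$$
Let ${\bf 1}_P$ be Arthur's characteristic function for a truncation parameter fixed once and for all. We have ${\bf 1}_{G'}=1$. The function
$$x\mapsto\sum_P(-1)^{|P|-1}\sum_{\gamma\in P(F)\bc G'(F)}{\bf 1}_P(\gamma x)K_P(\gamma x)$$
has compact support in $G'(F)J\bc G'(\aa)$ \cite[V.2]{Laf1}. Its integral is the truncated trace $\Tr(f)$.

Consider pairs $(M,\sigma)$, where $M$ is a standard Levi subgroup with $l$ blocks and $\sigma$ is an isotypic component of $\ad(M)$ trivial on $J$. We take them up to permutation of the blocks and twisting by $\Lambda_M$. Let $\Fix(\sigma)$ be the finite group of pairs $(w,\xi)$, where $w$ permutes blocks of equal size, $\xi\in\Lambda_M$, and $w(\sigma\otimes\xi)=\sigma$.

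\begin{theo}[Lafforgue]\label{lafforgue}
We have
$$\Tr(f)=\sum_{(M,\sigma)}\frac1{|\Fix(\sigma)|}\sum_{(w,\xi)\in\Fix(\sigma)}\Tr_{\sigma,w,\xi}(f),$$
where finitely many pairs contribute at a given level, and the terms are as follows.

{\rm (i)} Suppose that $w$ has at least two cycles. Let $L\ne G'$ be the Levi subgroup obtained by merging the blocks of each cycle. The term is a finite sum of integrals
$$\int_{\Lambda_L}\tr\big({\mathcal M}(\lambda)\,\Ind(\sigma\otimes\eta\lambda)(f)\big)\,d\lambda .$$
The characters $\eta\in\Lambda_M$ and the operators ${\mathcal M}(\lambda)$ do not depend on $f$, and ${\mathcal M}(\lambda)$ is continuous in $\lambda$.

{\rm (ii)} Suppose that $w$ is an $l$-cycle. The term is
$$\frac1l\sum_{\lambda\in\Lambda_M,\ w(\lambda)=\lambda w(\xi)}\tr\big({\mathcal M}_{w,\xi,\lambda}\,\Ind(\sigma\otimes\lambda)(f)\big),$$
where ${\mathcal M}_{w,\xi,\lambda}$ is a unitary self-intertwining operator, equal to the identity if $l=1$.
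\end{theo}

This is \cite[VI.2, Th\'eor\`eme 12]{Laf1}, which applies to $GL_r(D)$, with its misprints corrected as in \cite[Th\'eor\`eme I.9]{Laf2}, \cite[Theorem 4.3]{BRo} and \cite{Yu}. See \cite{LLe} for general groups. We have written the sum over classes of discrete quadruplets as an average over $\Fix(\sigma)$. In (ii) we have used that Lafforgue's function $\hat{\bf 1}_{G'}$ on the finite group $\Lambda_{G'}$ equals $|\Lambda_{G'}|$ at $1$ and vanishes elsewhere. The terms with $l=1$ add up to the trace on the discrete spectrum.

\subsection{The simple geometric side}

\begin{prop}\label{geom}
Assume $D\neq F$. Let $u$ be auxiliary, let $f_v\lra f'_v$ for $v\in V$, and let $f^{V,u}\in\hh(G(\aa^{V,u}))$. Set $f=f_V\otimes f^{V,u}\otimes h_N$ and $f'=f'_V\otimes f^{V,u}\otimes h_N$. Then $\Tr(f)=\Tr(f')$ for all large $N$.
\end{prop}

{\bf Proof.} The first three steps are written for $G'$, and they apply equally to $G$.

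{\it Step 1.} By Lemmas \ref{test} (a) and \ref{generic}, for large $N$ we have $K_P=0$ for every proper $P$. Fix such an $N$. Then $K_{G'}$ has compact support, and $\Tr(f')$ is its integral. Only regular $\gamma$ occur in $K_{G'}$, because of the support of $f'_V$. Only finitely many $z$ and finitely many polynomials $P_\gamma$ occur, since $F$ is discrete in $\aa$.

{\it Step 2.} We introduce a Harder-Narasimhan cutoff. Let $Y=D^r$. Let ${\mathcal L}=\prod{\mathcal L}_v$ be an open compact lattice in $Y_\aa$, with ${\mathcal L}_u$ stable under $K_u=GL_n(O_u)$. For a right $D$-subspace $W$ of $Y$, give volume one to $W_\aa/W$, and set $n_W=d\dim_DW$ and
$$y_W(x)=\frac1d\log\vol(W_\aa\cap x{\mathcal L})-\frac{n_W}{nd}\log\vol(x{\mathcal L}).$$
Up to normalization, these are degrees of subbundles of a vector bundle. So for fixed $x$ they form a discrete set which is bounded above. We have $y_0=y_Y=0$, and $y_{\gamma W}(z\gamma x)=y_W(x)$ for $\gamma\in G'(F)$ and $z\in J$. For $g$ in a compact set, $y_W(xg)-y_W(x)$ is bounded uniformly in $x$ and $W$. If $g$ preserves $W_\aa$, then
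\begin{equation}\label{equiv}
y_W(gx)=y_W(x)+\log|\nu(g|W)|-\frac{n_W}n\log|\nu(g)| .
\end{equation}
The exact sequence $0\to W\cap W'\to W\oplus W'\to W+W'\to0$ gives
\begin{equation}\label{super}
y_W+y_{W'}\le y_{W+W'}+y_{W\cap W'} .
\end{equation}
For $T>0$ set $p_W=Tn_W(n-n_W)$. If neither of $W$, $W'$ contains the other, then
\begin{equation}\label{sub}
p_W+p_{W'}\ge p_{W+W'}+p_{W\cap W'}+2T .
\end{equation}
Let $\chi_T$ be the characteristic function of the set where $y_W\le p_W$ for all $W$. By (B) it has compact support modulo $G'(F)J$. It tends to $1$ pointwise, so $\Tr(f')=\lim_T\int\chi_TK_{G'}$.

Suppose that $f'(zx^{-1}\gamma x)\ne0$. Then $y_{\gamma W}(x)\ge y_W(x)-b_0$ for all $W$, with $b_0$ depending only on $f'$. Let $W$ maximize $y_W(x)-p_W$. If $2T>b_0$ and $\gamma W\neq W$, then (\ref{super}) and (\ref{sub}) for $W'=\gamma W$ contradict maximality. So for large $T$, the value $\chi_T(x)$ is determined by the $\gamma$-stable subspaces alone. Unfolding gives
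\begin{equation}\label{unfold}
\int\chi_TK_{G'}=\sum_{z,\gamma}\int_{G'_\gamma(\aa)\bc G'(\aa)}f'(zx^{-1}\gamma x)\,v_{T,b(x^u)}(x_u)\,dx ,
\end{equation}
where $\gamma$ runs over conjugacy classes and the notation is as follows. For a family $b=(b_W)$ of real numbers indexed by the $\gamma$-stable $W\ne0,Y$, and for $x\in G_u$,
$$v_{T,b}(x)=\vol\{t\in G'_\gamma(F)J\bc G'_\gamma(\aa):\ y_W(tx)\le p_W+b_W\text{ for all such }W\}.$$
Moreover $b_W(x^u)=y_W(1)-y_W(x^u)$. Since $\gamma$ is regular, we may take representatives $x^u$ in a compact set. Then $b(x^u)$ is bounded.

{\it Step 3.} Let $b_1>0$ and $T\ge2b_1$. We claim that
$${\mathcal J}_{\gamma,T}=\int_{G'_{\gamma,u}\bc G_u}h_N(x^{-1}\gamma x)\,v_{T,b}(x)\,dx$$
does not depend on $b$, as long as all $|b_W|\le b_1$.

It suffices to increase one coordinate $b_W$ to $b'_W$. The change in $v_{T,b}(x)$ is the volume of the set defined by
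$$p_W+b_W<y_W(tx)\le p_W+b'_W,\qquad y_{W'}(tx)\le p_{W'}+b_{W'}\quad(W'\ne W).$$
If neither of $W$, $W'$ contains the other, the inequality for $W'$ follows from those for $W$, $W+W'$ and $W\cap W'$. Indeed (\ref{super}) and (\ref{sub}) give $y_{W'}(tx)\le p_{W'}-2T+3b_1$. Let $U$ be the unipotent radical of the stabilizer of $W$. By (\ref{equiv}), the remaining inequalities are invariant under left translation of $x$ by $U_u$.

As $\gamma$ is regular, $y\mapsto\gamma^{-1}y^{-1}\gamma y$ is a bijection of $U_u$ with constant Jacobian. So $\int_{U_u}h_N(x^{-1}y^{-1}\gamma yx)\,dy$ is a multiple of $\int_{U_u}h_N(x^{-1}\gamma yx)\,dy$, which vanishes for every $x$ by Lemmas \ref{test} (a) and \ref{generic}. Integrating first over $U_u$ proves the claim. For large $T$, the sum (\ref{unfold}) is therefore
$$\sum_{z,\gamma}\Phi(f'_V\otimes f^{V,u},z\gamma)\,{\mathcal J}_{\gamma,T}.$$

{\it Step 4.} By Lemma \ref{orbits}, every class $\gamma$ contributing for $G$ comes from a class $\gamma'$ of $G'(F)$. The orbital integrals outside $u$ agree. The centralizers are identified, and so are the sets of stable subspaces. Write $\gamma'=g\gamma g^{-1}$ in $G_u$. If $W$ corresponds to $W'$, the functions $y_W(x)$ and $y_{W'}(gx)$ on $G_u$ are right $K_u$-invariant and satisfy the same rule (\ref{equiv}). By the Iwasawa decomposition they differ by a constant. This constant can be absorbed in $b$, so Step 3 gives ${\mathcal J}_{\gamma,T}={\mathcal J}_{\gamma',T}$ for large $T$.\qed

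\subsection{The simple spectral side}\label{spectral}

We prove Proposition \ref{gl}. Fix $D\neq F$ and argue by induction on $r$. Let $\pi_0$ be a discrete series of $G$ or of $G'$. After an unramified unitary twist, it is trivial on $J$. Let $S\supset V$ be any finite set outside which $\pi_0$ is spherical and $a_v=1$, and let $c$ be the $S$-system of $\pi_0$. Take $f_v\lra f'_v$ for $v\in V$, and $f_v=f'_v$ arbitrary for $v\in S\setminus V$.

Let $\Tr_c(f_S)$ be the sum of the contributions of type (ii) in Theorem \ref{lafforgue} for which $\Ind(\sigma\otimes\lambda)$ has $S$-system $c$, evaluated at $f_S\otimes1_{K^S}$. Define $\Tr_c(f'_S)$ in the same way. We first show that
\begin{equation}\label{atoms}
\Tr_c(f_S)=\Tr_c(f'_S).
\end{equation}

Finitely many terms occur at the level of these functions. By Lemma \ref{multiplier}, choose $h\in\hh^S$ with $\hat h(c)=1$ which kills, on both groups, the other contributions of type (ii) and all families not containing $c$. Choose $u\notin S$ such that $h$ is the unit element at $u$. Set $R=R(c_u)$, and apply Proposition \ref{geom} to $f_S\otimes h\otimes h_N$ and $f'_S\otimes h\otimes h_N$.

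Consider a surviving integral of type (i). The family of $\sigma$ contains $c$, so $R(c(\sigma)_u)\le R$ by Lemma \ref{dominance}. Expanding $\hat h_N$ writes the integral as a sum of $n!$ terms
$$\zeta^N\int_{\Lambda_L}\chi(\lambda)^N\varphi(\lambda)\,d\lambda,\qquad|\zeta|\le R,$$
with $\varphi$ continuous and independent of $N$. The character $\chi$ has the form $\prod_jz_j^{s_j\deg u}$, where the $s_j$ are the sums of a permutation of $\mu$ over the blocks of $L$. They are non zero and add up to zero. So they are not proportional to the sizes of the blocks, and $\chi$ has infinite order. By the Riemann-Lebesgue lemma the integral is $o(R^N)$. Hence
$$\big(\Tr_c(f_S)-\Tr_c(f'_S)\big)\,\hat h_N(c_u)=o(R^N),$$
and Lemma \ref{test} (d) gives (\ref{atoms}).

We now examine the contributions of type (ii) with $l\ge2$. The condition on $\lambda$ shows that $\sigma\otimes\lambda$ is fixed by $w$, so $\sigma\otimes\lambda=\tau^{\otimes l}$. By (C) or by induction, $\tau$ is irreducible. By Theorem \ref{unitary} (a), so is $\Ind(\tau^{\otimes l})$. Thus ${\mathcal M}_{w,\xi,\lambda}$ is a scalar of modulus one.

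Let $q$ be the order of the stabilizer of $\sigma$ in $\Lambda_M$, so that $|\Fix(\sigma)|=l!\,q$. For a given $\tau$ there are $q$ choices of $\lambda$ and $(l-1)!$ choices of $w$, and these determine $\xi$. So the total coefficient of $\tr\Ind(\tau^{\otimes l})$ has modulus at most $l^{-2}\le1/4$.

By (C), there is at most one pair $(l,\tau)$, with $l\ge1$ and $\tau$ a discrete series of $GL_{n/l}$, such that $c=c(\tau)^{\boxplus l}$ almost everywhere. Every contribution for $G$ comes from this pair. By induction, so does every contribution for $G'$ with $l\ge2$. Therefore (\ref{atoms}) reads
$$\sum_{\pi'}\mm(\pi')\,\tr\pi'_S(f'_S)=\alpha\,\tr\Sigma_S(f_S)-\alpha'\,\tr\Sigma'_S(f'_S).$$
Here $\pi'$ runs over the classes of discrete series of $G'$ with $S$-system $c$, and $\Sigma$, $\Sigma'$ are irreducible and unitary. There are two cases. Either no discrete series of $G$ has $S$-system $c$, and $|\alpha|,|\alpha'|\le1/4$. Or $\Sigma$ is such a discrete series, $\alpha=1$ and $\alpha'=0$.

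The left side is the trace of an admissible semisimple representation of $G'_S$. It has finite length, because only finitely many discrete series of $G'$ have a given $S$-system. This is the finiteness theorem of \cite{BB} and \cite{Ba0}, used in the same way in \cite[\S4.7]{BRo}. (Finiteness for cuspidal representations suffices. By induction and (C), the system $c$ leaves finitely many possible cuspidal supports on proper Levi subgroups, and the representations of $G'_S$ induced from them have finite length.)

We may now apply Theorem \ref{unitary} (b) and the linear independence of traces. In the first case, every coefficient on the right has modulus at most $1/2$. The sum on the left is then empty, which contradicts the existence of $\pi_0$. So the second case holds. If $\Sigma$ is not $A$-compatible, the sum on the left is empty. If it is, the sum has a single term, with multiplicity one and with the local components stated in Proposition \ref{gl}. Since $\pi_0$ is arbitrary and $S$ may be enlarged, the proposition follows.\qed

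\subsection{Comparison with $H(\aa)$}\label{comparison}

We prove Theorem \ref{product}. Proposition \ref{gl} is now available for all central simple algebras over $F$ and over $E$. We may assume that $m>1$ and, after twisting, that $\pi$ is trivial on $a$. {\it In this subsection we replace $a$ by $a^2$, and $J$ accordingly.} Then $\tau$ and its conjugates are trivial on $J$.

If $E$ does not embed in $A$, every expression attached to $H$ below is taken to be zero. Otherwise fix the embedding, $\theta$ and $\beta$. By the Skolem-Noether theorem, choose $g_\theta\in G'(F)$ which induces $\theta$ on $E$ by conjugation.

Let $S\supset V$ be a finite set outside which $\pi$ and $\tau$ are spherical, $E$ is unramified, $a_v=1$, $\nu(g_\theta)$ is a unit, and the hypotheses of Theorem \ref{fl} hold. Fix $f_v\in\hh(G'_{v,\reg})$ and transfers $f_v^H$ for $v\in S$. Choose a place $u\notin S$ which splits completely in $E$. After conjugation by $K_u$, the group $H_u$ is a standard Levi subgroup of $G_u$. Set $c=c(\pi)$ and $R=R(c_u)$. For $h\in\hh^{S\cup\{u\}}$ we put
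$$f=f_S\otimes h\otimes\phi_N,\qquad f^H=f_S^H\otimes h^H\otimes\phi_N^H,$$
with $\phi_N^H$ as in (\ref{iwtransfer}). We consider the untruncated integrals
\begin{align*}
{\mathcal E}(f)&=\int_{G'(F)J\bc G'(\aa)}\ \sum_{z\in J}\sum_{\gamma\in G'(F)}f(zx^{-1}\gamma x)\,\omega(\nu(x))\,dx,\\
{\mathcal E}(f^H)&=\int_{H(F)J\bc H(\aa)}\ \sum_{z\in J}\sum_{\gamma\in H(F)}f^H(zx^{-1}\gamma x)\,dx .
\end{align*}

\begin{lemme}\label{elliptic}
For large $N$, every $\gamma$ which contributes to these integrals has $P_\gamma$ separable and irreducible over $F$. The integrals converge absolutely, and ${\mathcal E}(f)=\frac1m{\mathcal E}(f^H)$.
\end{lemme}

{\bf Proof.} At $u$, the roots of $P_\gamma$ have the distinct valuations $N\mu_i$. So $P_\gamma$ is separable, and by Lemma \ref{generic} it has no proper factor. Each integral therefore unfolds into a finite sum of orbital integrals, multiplied by the finite volumes of $G'_\gamma(F)J\bc G'_\gamma(\aa)$.

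In ${\mathcal E}(f)$, the term of $\gamma$ vanishes unless $\omega\circ\nu$ is trivial on $G'_\gamma(\aa)$. By class field theory this means that $E$ embeds in the field $F[\gamma]$. There are then $m$ embeddings. By the Skolem-Noether theorem, they correspond bijectively to the classes of $H(F)$ contained in the class of $\gamma$.

For $\gamma\in H(F)$ the centralizers in $H$ and in $G'$ coincide. We have $\prod_v\Delta_v(\gamma)=1$ by the product formula. Replacing $\gamma$ by $z\gamma$ multiplies this product by $\omega(z)^{k^2m(m-1)/2}$, which is $1$ because $z$ is a square. Since $f^H$ is a transfer of $f$ at every place, $\Phi(f^H,z\gamma)=\Phi_\omega(f,z\gamma)$.\qed

\begin{prop}\label{leading}
One can choose $h$, with $\hat h(c)=1$, so that as $N\to\infty$
$${\mathcal E}(f)=\tr\big(\pi'(f)I_\omega\big)+o(R^N),\qquad
{\mathcal E}(f^H)=\sum_{\tau_1}\tr\tau'_1(f^H)+o(R^N),$$
where $\tau_1$ runs over the $B$-compatible Galois conjugates of $\tau$.
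\end{prop}

{\bf Proof.} Let $K=K_S\times\ii\times K^{S,u}$, where $K_S$ is so small that $f$ is $K$-biinvariant and $\omega\circ\nu$ is trivial on $K$. The set ${\mathcal X}=G'(F)J\bc G'(\aa)/K$ is discrete. Write $L^2({\mathcal X})=L_0\oplus L_1$, where $L_0=(\pi')^K$ is finite dimensional and $L_1$ is its orthogonal complement. Multiplication by $\omega\circ\nu$ is a unitary operator $I_\omega$ which preserves both summands. Make the same definitions for $H$, with $L_0=\bigoplus(\tau_1')^K$ and with the identity in place of $I_\omega$. Systems and families for $H$ are carried to $G$ by $c\mapsto c^F$.

{\it Step 1: the choice of $h$.} Let $\sigma=\otimes_{j=1}^l\sigma_j$ be a discrete series of a Levi subgroup of $G'$. Suppose that its twist by $z\in(\cc^\times)^l$ has system $c$ outside $S\cup\{u\}$. Apply Proposition \ref{gl} to the $\sigma_j$, and then (C). The cuspidal representations underlying the twisted $\sigma_j$ are exactly those underlying $\pi$. So $\sigma_u$ is spherical, and the equality of parameters also holds at $u$. If all $|z_j|=1$, then $l=1$ and the twist of $\sigma$ is $\pi'$.

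For $H$ the hypothesis is $(\boxplus_jc(\sigma_j\otimes z_j))^F=c$. On restricting the unramified parameters to $E$ it gives
$$\boxplus_{i,j}\ \theta^ic(\sigma_j\otimes z_j)=\boxplus_i\ \theta^ic(\tau)$$
at almost all places of $E$. By (C), the underlying cuspidal representations agree. So $\sigma$ is spherical above $u$, and the equality holds at a place above $u$. Since $u$ splits completely, this says that the twist of $\sigma_u$ has parameter $c_u$. If all $|z_j|=1$, then $l=1$ and the twist of $\sigma$ is one of the $\tau_1'$.

By (A) and Lemma \ref{multiplier}, choose $h$ with $\hat h(c)=1$ which kills, for both groups, the discrete series in $L_1$ and the families not containing $c$. Each remaining $\sigma$ has $l\ge2$, and reaches $c$ only by a non unitary twist. Lemma \ref{dominance} gives $R(c(\sigma)_u)<R$.

The remaining steps are the same for the two groups, and we write them for $G'$.

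{\it Step 2: norms.} Let $\sigma$ be one of the remaining representations, and let $\lambda$ be unitary. On the Iwahori invariants of $\Ind(\sigma\otimes\lambda)_u$, which have dimension at most $n!$, the operator $\phi_1$ has norm at most $\|\phi_1\|_{L^1}$. By Lemma \ref{test} (c), its spectral radius is at most $R(c(\sigma)_u)$. Triangularizing it in an orthonormal basis, we see that its $N$-th power has norm $O(N^{n!}R(c(\sigma)_u)^N)$, uniformly in $\lambda$. The other factors of $f$ are fixed and have bounded norm. So there is $R_1<R$ such that
$$\|f|_{L_1}\|=O(R_1^N).$$
The same argument gives $\|f|_{L_0}\|=O(N^{n!}R^N)$. For $H$ one treats each term of (\ref{iwtransfer}) separately.

{\it Step 3: support.} Suppose that $x\in a^e{\mathcal C}$ and $f(zx^{-1}\gamma x)\neq0$. The entries $a^{e_j-e_i}\gamma_{ij}$ of $a^{-e}\gamma a^e$ then lie in a fixed compact set outside $u$, and have size $\exp O(N)$ at $u$. If $\gamma_{ij}\ne0$, the product formula for its reduced norm gives $e_j-e_i\le O(N)$. By Lemma \ref{elliptic}, $\gamma$ lies in no proper parabolic subgroup. So for each $s<r$ there is a non zero entry $\gamma_{ij}$ with $j\le s<i$. Hence all $e_s-e_{s+1}$ are $O(N)$, and $e_1\le bN$ for a constant $b>0$.

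Let ${\mathcal X}_N\subset{\mathcal X}$ be the image of the union of the $a^e{\mathcal C}$ with $e_1\le bN$. It has $O(N^r)$ elements. Let $Q_N$ be the orthogonal projection onto the functions supported in ${\mathcal X}_N$. The integrand of ${\mathcal E}(f)$ is the diagonal value of the kernel of the operator $f\circ I_\omega$, and it is supported in ${\mathcal X}_N$. Therefore
$${\mathcal E}(f)=\tr(Q_N\circ f\circ I_\omega).$$

{\it Step 4.} The contribution of $L_1$ to this trace is at most the rank of $Q_N$ times $\|f|_{L_1}\|$, so it is $O(N^rR_1^N)$. By (B), the norm of $1-Q_N$ on $L_0$ decreases exponentially with $N$. So the contribution of $L_0$ is $\tr(\pi'(f)I_\omega)+O(\exp(-\epsilon N)N^{n!}R^N)$ for some $\epsilon>0$. Both errors are $o(R^N)$.\qed

\medskip
We can now finish the proof of Theorem \ref{product}. Write $I_\omega=I_S\otimes\bigotimes_{v\notin S}I_v^0$, where $I_v^0$ is the $\omega_v$-operator fixing the spherical vector. Note that $I_u^0$ is the identity. For each $\tau_1$, the representation induced from $\tau'_{1,u}$ is irreducible and spherical with parameter $c_u$, so it is $\pi_u$. Thus $\tr\tau'_{1,u}(\phi_N^H)=\tr\pi_u(\phi_N)$. Lemma \ref{elliptic}, Proposition \ref{leading} and Lemma \ref{test} (d) now give
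\begin{equation}\label{twisted}
\tr\big(\pi'_S(f_S)I_S\big)=\frac1m\sum_{\tau_1}\tr\tau'_{1,S}(f_S^H).
\end{equation}
By Theorem \ref{integrable}, the left side is non zero for some $f_S$. So $E$ embeds in $A$, and some conjugate of $\tau$ is $B$-compatible.

Conjugation by $g_\theta$ is an $F$-automorphism of $H$. It permutes the discrete series and acts on their systems through $\theta$. Hence all $m$ conjugates of $\tau$ are $B$-compatible, which proves (a).

This automorphism preserves Haar measures, since its $m$-th power is inner. At every place we have
$$\tilde\Delta(g_\theta\gamma g_\theta^{-1})=(-1)^{k(m-1)}\tilde\Delta(\gamma),\qquad
\Phi_{\omega_v}(f_v,g_\theta\gamma g_\theta^{-1})=\omega_v(\nu(g_\theta))\,\Phi_{\omega_v}(f_v,\gamma).$$
So it multiplies the orbital integrals of $f_S^H$ by $\prod_{v\in S}\omega_v((-1)^{k(m-1)}\nu(g_\theta))=1$. The $m$ terms on the right of (\ref{twisted}) are therefore equal, and
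$$\tr\big(\pi'_S(f_S)I_S\big)=\prod_{v\in S}\tr\tau'_v(f_v^H).$$

By Schur's lemma, $I_S$ is a tensor product of local $\omega_v$-operators. Both sides are thus tensor products of non zero linear forms in the $f_v$. The factors are proportional place by place, and the product of the constants is one. This means that $I(\pi'_v,\tau'_v)$ exists for $v\in S$, and that $I_S=\bigotimes_{v\in S}I(\pi'_v,\tau'_v)$. For $v\notin S$, the same conclusion for $S\cup\{v\}$ shows that $I(\pi'_v,\tau'_v)=I^0_v$. This proves (b).\qed

\subsection{Restriction of automorphic forms}\label{restriction}

We turn to the groups (\ref{standard}). Let $J_1=\prod_ia^\z\subset Z(\aa)$, viewed in the center of ${\bf A}^\times(\aa)$. Every parameter contains a representation trivial on $J_1$. Twisting $\Pi$, and its descents accordingly, changes neither the restrictions of functions nor the operators $I_{\omega,v}$. So we may assume that our representatives $\Pi'=\Pi'_\psi$ are trivial on $J_1$. The group $X_\psi$ acts on $\Pi'_\psi$ by the operators $I_\omega$, which commute with $\bg'(\aa)$.

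\begin{prop}\label{res}
Restriction of functions is an isomorphism of $\bg'(\aa)$-modules
$$\bigoplus_{\psi\ {\rm compatible}}(\Pi'_\psi)^{X_\psi}\longrightarrow\ad(\bg').$$
\end{prop}

{\bf Proof.} The map $\delta$ sends ${\mathcal Y}_+=\bg'_+(F)J_1\bc\bg'_+(\aa)$ onto the compact group $Q=Z(F)\delta(J_1)\bc Z(\aa)$. Since $\delta$ is onto on rational points, the fiber over $1$ is ${\mathcal Y}=\bg'(F)\bc\bg'(\aa)$. Let $K$ be an open compact subgroup of $\bg'_+(\aa)$, so small that $\delta(K)$ injects in $Q$. The inverse image of $\delta(K)$ is the open set ${\mathcal Y}K$, and
\begin{equation}\label{thick}
{\mathcal Y}K/K={\mathcal Y}/(K\cap\bg'(\aa)),
\end{equation}
with proportional measures. The group $J_{\bg'}J_1$ has finite index in $J_{\bg'_+}$.

By (\ref{thick}), a function in $\Pi'$ restricts to a function which is square integrable modulo $J_{\bg'}$. The restriction of the representation $\Pi'$ to $\bg'(\aa)$ is a direct sum of irreducible admissible representations (see the beginning of Section \ref{end}). So the restricted functions lie in $\ad(\bg')$.

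We show that the map is onto. Let $\varphi\in\ad(\bg')$ transform under $J_{\bg'}$ by a character $\xi$. Let ${\mathcal V}$ be the space of smooth $\xi$-equivariant functions on ${\mathcal Y}_+$ all of whose right translates restrict to elements of $\ad(\bg')$. A $K$-invariant element of ${\mathcal V}$ is determined by finitely many such restrictions, since $Q/\delta(K)$ is finite. So ${\mathcal V}$ is admissible and consists of square integrable functions. It follows that ${\mathcal V}\subset\ad(\bg'_+)$.

For small $K$, use (\ref{thick}) to extend $\varphi$ to a $K$-invariant function supported on ${\mathcal Y}K$. This extension lies in ${\mathcal V}$, because $\ad(\bg')$ is stable under conjugation by $\bg'_+(F)$. By Proposition \ref{gl}, it is a sum of functions belonging to twists of the $\Pi'_\psi$ by characters of $Q$. Multiplication by such a character does not change the restriction, and neither does averaging over $X_\psi$. So $\varphi$ is in the image.

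We show that the map is injective. Suppose that $\varphi=\sum\varphi_\psi$, with $\varphi_\psi\in(\Pi'_\psi)^{X_\psi}$, vanishes on ${\mathcal Y}$. For small $K$ it vanishes on ${\mathcal Y}K$. Hence $\sum_\omega(\omega\circ\delta)\varphi=0$, where $\omega$ runs over the characters of $Q/\delta(K)$. The component of this sum in $\Pi'_\psi$ is a positive multiple of $\varphi_\psi$. So $\varphi_\psi=0$.\qed

\subsection{End of the proof}\label{end}

In an irreducible spherical representation of $GL_n(F_v)$, the vectors fixed by $SL_n(O_v)$ form the spherical line. Indeed they are sums of eigenvectors of $GL_n(O_v)$ for characters $\chi\circ\det$, and the cuspidal support shows that no ramified twist is spherical. So at almost all places, $\Pi'_v$ contains exactly one $\bg'(O_v)$-spherical constituent, and it contains it once. Therefore
$$\Pi'|_{\bg'(\aa)}=\bigoplus_\pi\ \pi\otimes\bigotimes_v\Hom_{\bg'_v}(\pi_v,\Pi'_v),$$
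where $\pi$ runs over the irreducible admissible representations of $\bg'(\aa)$.

\smallskip
{\bf Proof of Theorem \ref{mult}.} Proposition \ref{res} gives the decomposition, with ${\mathcal A}_\psi\simeq(\Pi')^{X_\psi}$. This space is non zero, because some function in $\Pi'$ does not vanish at $1$. The number $\mm_\psi(\pi)$ is the dimension of the space of $X_\psi$-invariants in $\bigotimes_v\Hom_{\bg'_v}(\pi_v,\Pi'_v)$. By Theorem \ref{product}, $\omega$ acts on this tensor product by $\bigotimes_vI_{\omega,v}$, with trace $\prod_v\langle\omega,\pi_v\rangle$. Averaging over $X_\psi$ gives the formula.\qed

\smallskip
{\bf Proof of Theorem \ref{main}.} Let $\psi$ be compatible. Let $\pp_\psi$ and $\pp'_\psi=\lj(\pp_\psi)$ be the packets of $\Pi_V$ and $\Pi'_V$.

Fix $\omega\in X_\psi$ and $v\in V$, and consider the sum of the $\langle\omega,\pi_v\rangle$ over the packet of $\Pi'_v$. An element $g\in\bg'_{+,v}$ permutes this packet, and conjugates $I_{\omega,v}$ into $\omega_v(\delta(g))I_{\omega,v}$. So the sum is zero if $\omega_v\ne1$. If $\omega_v=1$, then $I_{\omega,v}$ is the identity by Lemma \ref{split}, and the sum is the length of the packet. Let $X_\psi^0$ be the subgroup of those $\omega$ which are trivial at all places of $V$. Theorem \ref{mult} gives
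\begin{equation}\label{average}
\frac1{\ell(\pp'_\psi)}\sum_{\pi'_V\in\pp'_\psi}\mm_\psi(\pi'_V\otimes\pi^V)
=\frac1{|X_\psi|}\sum_{\omega\in X^0_\psi}\prod_{v\notin V}\langle\omega,\pi_v\rangle .
\end{equation}
The same argument gives the same formula for $\bg$ and $\pp_\psi$. We check that the two right sides agree.

Let $\omega\in X_\psi^0$, and let $E_i/F_i$ be the extension, of degree $m_i$, attached to $\omega_i$. By Theorem \ref{product} (a), $E_i$ embeds in $A_i$. It splits completely at each place where $D_i$ ramifies. At such a place $A_i$ therefore contains an idempotent of reduced rank $n_i/m_i$, so the local index divides $n_i/m_i$. Since $d_i$ is the least common multiple of the local indices, we get
\begin{equation}\label{divides}
m_i\,|\,r_i .
\end{equation}
We may thus embed $E_i$ in $M_{r_i}(F_i)$. This is a subalgebra both of $A_i=M_{r_i}(D_i)$ and of $M_{n_i}(F_i)=M_{r_i}(M_{d_i}(F_i))$, and the identifications of Section \ref{groups} are the identity on it. Use this embedding, and the same $\theta$, $\beta$ and descent, for both groups. For $v\notin V$ the identities (\ref{identity}) which define $I_{\omega,v}$ are then the same for $\bg$ and $\bg'$. Hence so are the numbers $\langle\omega,\pi_v\rangle$.

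So the left side of (\ref{average}) has the same value for the two groups. Summing over the compatible $\psi$ with $\lj(\pp_\psi)=\pp'$ proves the theorem.\qed

\section{Two consequences}

{\bf 1.} All the terms in Theorem \ref{main} are non negative. So every discrete series $\pi'$ of $\bg'$ has a transfer: there is a discrete series $\pi$ of $\bg$ with $\pi_v\simeq\pi'_v$ at {\it every} place outside $V$, such that $\lj$ maps the packet of $\pi_V$ to the packet of $\pi'_V$. Conversely, every discrete series of $\bg$ whose packet at $V$ is compatible is the transfer of a discrete series of $\bg'$.

\medskip
{\bf 2.} Let $\bg'=SL_1(D)$, the derived group of the group studied in \cite{BRo}. By (\ref{divides}), $X^0_\psi$ is trivial. Let $\psi$ be compatible, and let $\pi^V$ be any irreducible constituent of $\Pi^V$, with multiplicity $e(\pi^V)$. Then (\ref{average}) becomes
$$\sum_{\pi'_V\in\pp'_\psi}\mm_\psi(\pi'_V\otimes\pi^V)=\frac{e(\pi^V)\,\ell(\pp'_\psi)}{|X_\psi|}.$$
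In particular, every such $\pi^V$ extends to an automorphic representation of $SL_1(D)$.

Here is the analogue of an example in \cite{LL}. Let $p$ be odd and let $D$ be a quaternion division algebra. By weak approximation, choose a biquadratic extension of $F$ which has degree $4$ at every place of $V$. Embed its Galois group in $PGL_2(\cc)$, and lift this projective representation by Tate's theorem. The corresponding cuspidal representation $\Pi$ of $GL_2$ has $|X_\psi|=4$, and $e(\pi^V)=1$ by uniqueness of Whittaker models.

For $v\in V$, the representation $\Pi'_v$ is a twist of a level zero representation of dimension $2$. It has four self-twists, so $SL_1(D_v)$ acts on it by scalars. Thus $\pp'_\psi$ has one element and length $2^{|V|}$, and
$$\mm_\psi(\pi'_V\otimes\pi^V)=2^{|V|-2}.$$
On $SL_2$, the packet $\pp_\psi$ has $4^{|V|}$ elements, and a quarter of them occur with $\pi^V$, each once. The individual multiplicities differ by an unbounded factor as $D$ varies, while both averages equal $1/4$.

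\begin{thebibliography}{BLZZ}

\bibitem[Ar]{Ar} J. Arthur, {\it The trace formula in invariant form}, Ann. of Math. 114 (1981).

\bibitem[ABPS]{ABPS} A.-M. Aubert, P. Baum, R. Plymen, M. Solleveld, {\it The local Langlands correspondence for inner forms of $SL_n$}, arXiv:1305.2638.

\bibitem[Ba0]{Ba0} A. I. Badulescu, {\it Correspondance de Jacquet-Langlands pour les corps locaux de caract\'eristique non nulle}, Ann. Sci. \'Ecole Norm. Sup. 35 (2002).

\bibitem[Ba]{Ba} A. I. Badulescu, {\it Global Jacquet-Langlands correspondence, multiplicity one and classification of automorphic representations}, with an appendix by N. Grbac, Invent. Math. 172 (2008).

\bibitem[BB]{BB} A. I. Badulescu, {\it Un th\'eor\`eme de finitude}, with an appendix by P. Broussous, Compositio Math. 132 (2002).

\bibitem[BHLS]{BHLS} A. I. Badulescu, G. Henniart, B. Lemaire, V. S\'echerre, {\it Sur le dual unitaire de $GL_r(D)$}, Amer. J. Math. 132 (2010).

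\bibitem[BRe]{BRe} A. I. Badulescu, D. Renard, {\it Unitary dual of $GL(n)$ at archimedean places and global Jacquet-Langlands correspondence}, Compositio Math. 146 (2010).

\bibitem[BRo]{BRo} A. I. Badulescu, Ph. Roche, {\it Global Jacquet-Langlands correspondence for division algebras in characteristic $p$}, arXiv:1302.5289.

\bibitem[BLZZ]{BLZZ} R. Beuzart-Plessis, Y. Liu, W. Zhang, X. Zhu, {\it Isolation of cuspidal spectrum, with application to the Gan-Gross-Prasad conjecture}, Ann. of Math. 194 (2021).

\bibitem[Ca1]{Ca1} W. Casselman, {\it Characters and Jacquet modules}, Math. Ann. 230 (1977).

\bibitem[Ca2]{Ca2} W. Casselman, {\it The unramified principal series of $p$-adic groups I}, Compositio Math. 40 (1980).

\bibitem[FL]{FL} M. Fatou, B. Lemaire, {\it Induction automorphe: repr\'esentations unitaires et spectre r\'esiduel}, arXiv:2505.02775.

\bibitem[Fl]{Fl} Y. Flicker, {\it Regular trace formula and base change for $GL(n)$}, Ann. Inst. Fourier 40 (1990).

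\bibitem[HH]{HH} G. Henniart, R. Herb, {\it Automorphic induction for $GL(n)$ (over local non-archimedean fields)}, Duke Math. J. 78 (1995).

\bibitem[HL1]{HL1} G. Henniart, B. Lemaire, {\it Int\'egrales orbitales tordues sur $GL(n,F)$ et corps locaux proches: applications}, Canad. J. Math. 58 (2006).

\bibitem[HL2]{HL2} G. Henniart, B. Lemaire, {\it Changement de base et induction automorphe pour $GL_n$ en caract\'eristique non nulle}, M\'em. Soc. Math. Fr. 124 (2011).

\bibitem[HS]{HS} K. Hiraga, H. Saito, {\it On $L$-packets for inner forms of $SL_n$}, Mem. Amer. Math. Soc. 215 (2012).

\bibitem[JL]{JL} H. Jacquet, R. P. Langlands, {\it Automorphic forms on $GL(2)$}, Lecture Notes in Math. 114 (1970).

\bibitem[JS]{JS} H. Jacquet, J. Shalika, {\it On Euler products and the classification of automorphic forms II}, Amer. J. Math. 103 (1981).

\bibitem[Lab]{Lab} J.-P. Labesse, {\it Stabilisation et germes pour $SL(2)$ en toutes caract\'eristiques}, arXiv:2411.14820.

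\bibitem[LL]{LL} J.-P. Labesse, R. P. Langlands, {\it $L$-indistinguishability for $SL(2)$}, Canad. J. Math. 31 (1979).

\bibitem[LLe]{LLe} J.-P. Labesse, B. Lemaire, {\it La formule des traces tordue pour les corps de fonctions}, arXiv:2102.02517.

\bibitem[LS]{LS} J.-P. Labesse, J. Schwermer, {\it Central morphisms and cuspidal automorphic representations}, arXiv:1812.03033.

\bibitem[Laf1]{Laf1} L. Lafforgue, {\it Chtoucas de Drinfeld et conjecture de Ramanujan-Petersson}, Ast\'erisque 243 (1997).

\bibitem[Laf2]{Laf2} L. Lafforgue, {\it Chtoucas de Drinfeld et correspondance de Langlands}, Invent. Math. 147 (2002).

\bibitem[Le1]{Le1} B. Lemaire, {\it Int\'egrabilit\'e locale des caract\`eres tordus de $GL_n(D)$}, J. reine angew. Math. 566 (2004).

\bibitem[Le2]{Le2} B. Lemaire, {\it Int\'egrabilit\'e locale des caract\`eres de $SL_n(D)$}, Pacific J. Math. 222 (2005).

\bibitem[LV]{LV} E. Lindenstrauss, A. Venkatesh, {\it Existence and Weyl's law for spherical cusp forms}, Geom. Funct. Anal. 17 (2007).

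\bibitem[MW1]{MW1} C. M\oe glin, J.-L. Waldspurger, {\it Le spectre r\'esiduel de $GL(n)$}, Ann. Sci. \'Ecole Norm. Sup. 22 (1989).

\bibitem[MW2]{MW2} C. M\oe glin, J.-L. Waldspurger, {\it Spectral decomposition and Eisenstein series}, Cambridge Tracts in Math. 113 (1995).

\bibitem[Se]{Se} V. S\'echerre, {\it Proof of the Tadi\'c conjecture (U0) on the unitary dual of $GL_m(D)$}, J. reine angew. Math. 626 (2009).

\bibitem[Sh]{Sh} J. Shalika, {\it The multiplicity one theorem for $GL_n$}, Ann. of Math. 100 (1974).

\bibitem[Wa]{Wa} J.-L. Waldspurger, {\it Sur les int\'egrales orbitales tordues pour les groupes lin\'eaires: un lemme fondamental}, Canad. J. Math. 43 (1991).

\bibitem[Yu]{Yu} H. Yu, {\it Comptage des syst\`emes locaux $\ell$-adiques sur une courbe}, arXiv:1807.04659.

\bibitem[YZ]{YZ} Z. Yun, W. Zhang, {\it Shtukas and the Taylor expansion of $L$-functions}, Ann. of Math. 186 (2017).

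\end{thebibliography}

\end{document}
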